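\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\pr}{pr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\title{The classical limit of contact non-squeezing in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
\noindent
Eliashberg, Kim and Polterovich (2006) discovered that prequantized balls in $\R^{2n}\times S^1$ are flexible at small scale and rigid at large scale. We show that for $n=2$ the rigidity that appears at large scale is that of four-dimensional symplectic topology. Although contactomorphisms preserve no volume, the symplectic volume obstructs contact squeezing at all sufficiently large scales. Moreover, the optimal constant for squeezing the prequantization of a concave toric domain into that of a convex one converges, as the scale grows, to the optimal constant for symplectic embeddings. In particular the Fibonacci staircase of McDuff and Schlenk is the classical limit of a contact squeezing problem. The proof turns a contact squeezing into a convex symplectic $6$-manifold with an action of a finite cyclic group, and counts holomorphic curves of higher genus in it modulo the order of the group.
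\end{abstract}

\maketitle

\section{Introduction}

Let $\omega_0=\sum_j dx_j\wedge dy_j$ be the standard symplectic form of $\R^{2n}=\C^n$, and let $B^{2n}(R)=\{\pi|z|^2<R\}$ be the open ball of capacity $R$. Symplectic embeddings preserve the volume, and since the work of Gromov \cite{Gromov} they are known to satisfy many further constraints. In dimension four these constraints have been determined completely for packings by balls \cite{MP,Biran,LL-canonical}, for ellipsoids \cite{MSch}, and for embeddings of concave toric domains into convex ones \cite{CG}. The present article is about the extent to which they survive in contact topology.

We work in $\R^{2n}\times S^1$, where $S^1=\R/\Z$, with the contact structure defined by\footnote{The map $\theta\mapsto-\theta$ converts this form, up to sign, into the one used in \cite{EKP,FSZ}. It preserves all the domains that we consider.}
\[
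\alpha_0=d\theta+\sum_{j=1}^n\frac{x_j\,dy_j-y_j\,dx_j}{2}\,.
\]
The \emph{prequantization} of a subset $U$ of $\R^{2n}$ is $\widehat U=U\times S^1$. Following \cite{Fraser,FSZ}, a \emph{coarse contact squeezing} of $\widehat U$ into $\widehat V$ is a compactly supported contactomorphism of $\R^{2n}\times S^1$ that sends the closure of $\widehat U$ into $\widehat V$. It is a \emph{contact squeezing} if it is the time-1 map of a compactly supported contact isotopy. Compactly supported Hamiltonian diffeomorphisms of $\R^{2n}$ lift to such maps, so contact squeezing is at least as flexible as symplectic squeezing.

Eliashberg, Kim and Polterovich \cite{EKP} found that at small scale it is far more flexible. For $n>1$, any compact subset of the prequantization of the cylinder $B^2(1)\times\R^{2n-2}$ can be squeezed into the prequantization of an arbitrarily small ball. They also proved that $\widehat{B^{2n}(R_1)}$ cannot be squeezed into $\widehat{B^{2n}(R_2)}$ when the interval $[R_2,R_1]$ contains a positive integer. Sandon \cite{San11} obtained this with generating functions. The extension to all $1\le R_2\le R_1$ is due to Chiu \cite{Chiu} and Fraser \cite{Fraser}, and was proved with generating functions by Fraser, Sandon and Zhang \cite{FSZ}. We refer to \cite{Arlove,Uljarevic} for other ambient manifolds.

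As explained in \cite{EKP}, the length of the circle plays in these results the role of the Planck constant, so that enlarging the domains amounts to taking a classical limit. It is then natural to ask whether contact squeezing turns into symplectic embedding in this limit. The obstructions known so far do not decide the question. They are contact counterparts of capacities of Ekeland--Hofer type: for instance, on convex toric domains the contact capacities of Zhang \cite{Zhang} are determined by the Gutt--Hutchings capacities \cite{GH}. These do not prevent a four-dimensional ellipsoid $E(1,a)$, with $a$ as large as we like, from entering a ball of capacity greater than $2$. Even the most elementary symplectic obstruction, the volume, has no evident contact analogue, since a contactomorphism can contract or expand any volume form.

We show that in $\R^4\times S^1$ the volume reappears at large scale, together with all the finer obstructions recalled above. From now on $n=2$ and $B(R)=B^4(R)$. For $U\subset\R^4$ and $\lambda>0$ we write $\lambda U=\{\sqrt\lambda\,z\mid z\in U\}$, so that $\lambda B(R)=B(\lambda R)$.

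\begin{thm}[Volume obstruction at large scale]\label{thm: volume}
Let $U$ and $V$ be bounded open subsets of $\R^4$, with $\R^4\smallsetminus\overline V$ connected. If $\vol(U)>\vol(\overline V)$ then for all sufficiently large $\lambda$ there is no coarse contact squeezing of $\widehat{\lambda U}$ into $\widehat{\lambda V}$.
\end{thm}

A \emph{toric domain} is the interior of a set $\{(z_1,z_2)\mid(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\}$, where $\Omega$ is a compact neighborhood of the origin in the first quadrant. As in \cite{CG}, it is \emph{convex} if $\Omega$ is convex, and \emph{concave} if $\Omega$ is the region under the graph of a convex function that decreases to zero. Ellipsoids are both concave and convex, and polydisks are convex. Put
\begin{align*}
e(U,V)&=\inf\{\,a>0\mid U\text{ embeds symplectically into }aV\,\}\,,\\
e_\lambda(U,V)&=\inf\{\,a>0\mid\text{there is a coarse contact squeezing of }\widehat{\lambda U}\text{ into }\widehat{\lambda aV}\,\}\,.
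\end{align*}

\begin{thm}[Classical limit]\label{thm: limit}
If $U$ is a concave toric domain and $V$ is a convex toric domain in $\R^4$ then
\[
\lim_{\lambda\to\infty}e_\lambda(U,V)=e(U,V)\,.
\]
The same holds if $e_\lambda$ is defined using contact squeezings instead of coarse ones.
\end{thm}

For example, $e_\lambda\big(E(1,a),B(1)\big)$ converges to the function computed by McDuff and Schlenk \cite{MSch}. This function is the Fibonacci staircase for $1\le a\le\big(\frac{1+\sqrt5}{2}\big)^4$ and is equal to $\sqrt a$ for $a\ge(17/6)^2$. Thus the circle factor does not behave like a stabilization: after multiplying by $\R^2$, every $E(1,a)$ embeds into a ball of fixed size \cite{Guth,Hind}.

Both theorems are deduced from an inequality for contact ball packings that holds at finite scale. The symplectic packings of $B(R_0)$ by balls of capacities $R_1,\dots,R_k$ are governed by the inequalities $\sum_i m_iR_i\le dR_0$, where $(d;m_1,\dots,m_k)$ runs over certain homology classes of the $k$-fold blow-up of $\CP^2$. We call these classes \emph{admissible}. They are defined in Section \ref{section: curves}, and satisfy $d\ge1$ and $0\le m_i\le d$. In contact topology each of these inequalities holds up to an error that does not depend on the scale.

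\begin{thm}[Contact packing inequalities]\label{thm: packing}
Let $B_1,\dots,B_k$ be disjoint symplectically embedded closed balls in $\R^4$, of capacities $R_1,\dots,R_k$. Suppose that a compactly supported contactomorphism of $\R^4\times S^1$ sends $\widehat{B_1}\cup\dots\cup\widehat{B_k}$ into $\widehat{B(R_0)}$. Then
\[
\sum_{i=1}^k m_iR_i\le dR_0+6d^3
\]
for every admissible class $(d;m_1,\dots,m_k)$ with $2d\le\min(R_1,\dots,R_k)$.
\end{thm}

Like the proofs in \cite{Chiu,Fraser,FSZ}, ours relies on a cyclic symmetry. We use the same one as Fraser \cite{Fraser}, namely the deck transformations of a finite cover of $\R^4\times S^1$. The core of the article is the following equivariant statement.

\begin{prop}\label{prop: equivariant}
In the situation of Theorem \ref{thm: packing}, suppose that $R_0,\dots,R_k$ are positive integers and that the contactomorphism commutes with the shift $\theta\mapsto\theta+\frac1q$ for a prime $q$. Let $(d;m_1,\dots,m_k)$ be an admissible class with $d<q$, such that $dR_j-m_jR_0$ is not divisible by $q$ for some $j\geq 1$. Then
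\[
\sum_{i=1}^k m_iR_i-dR_0\le d^2-\sum_{i=1}^k m_i^2\,.
\]
\end{prop}

Let us deduce Theorem \ref{thm: packing} from it. We may assume that some $m_j$ is not zero. Choose a prime $q$ with $d<q\le2d$, and let $R_i'=\lfloor R_i/q\rfloor\ge1$ for $i\ge1$. Since $0<m_j<q$, one of the two integers $R_0'=\lceil R_0/q\rceil$ and $R_0'=\lceil R_0/q\rceil+1$ is such that $q$ does not divide $dR_j'-m_jR_0'$. Shrink each $B_i$ to a ball of capacity $qR_i'$, and enlarge $B(R_0)$ to $B(qR_0')$. The map $(z,\theta)\mapsto(\sqrt q\,z,q\theta)$ is a $q$-fold covering of $\R^4\times S^1$ that multiplies $\alpha_0$ by $q$. Our contactomorphism is the identity outside a compact set, so it has a compactly supported lift, and this lift commutes with the deck transformations. Proposition \ref{prop: equivariant} applies to the lift, with capacities $R_0',\dots,R_k'$. Using $R_i\le q(R_i'+1)$ and $R_0\ge q(R_0'-2)$ we obtain
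\[
\sum_i m_iR_i-dR_0\le q\Big(d^2-\sum_i m_i^2+\sum_i m_i+2d\Big)\le q\,(d^2+2d)\le6d^3\,.
\]

We now explain the proof of Proposition \ref{prop: equivariant}. McDuff and Polterovich \cite{MP} convert a symplectic packing into a symplectic form in the class $L=(R_0;R_1,\dots,R_k)$ on a blow-up $X$ of $\CP^2$. A contact packing gives no such form. We show that it gives instead a symplectic structure on the total space $W$ of the line bundle $N\to X$ with $c_1(N)=-L$. This structure is convex at infinity, and is invariant by a $\Z_q$-action that fixes exactly the zero section $X$. Suppose that the inequality fails for a class $A$. By the work of Taubes, $A$ is represented by holomorphic curves in $X$, and $N$ has so large a degree on them that they move off $X$ in $W$. We count the curves of class $A$ in $W$ that satisfy suitable incidence conditions. By convexity the count is zero. On the other hand, the curves in $X$ contribute a number that is prime to $q$, and $\Z_q$ acts freely on the set of all the other curves. This is a contradiction.

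The idea that moving holomorphic spheres are incompatible with convexity goes back to McDuff \cite{McDuff-convex}. To see the volume, however, we need curves of arbitrarily high genus. Curves that leave $X$ could then cancel those in $X$, and it is the symmetry that excludes this, by a fixed point principle in the tradition of Conner--Floyd \cite{CF} and Atiyah--Segal \cite{AS}. Transversality cannot be achieved equivariantly, and a rational virtual count would lose the divisibility by $q$. We therefore count in K-theory, as in \cite{AMS23}, using the global Kuranishi charts of \cite{AMS21,AMS23,HS}. Only one almost complex structure and one chart are involved, so no invariance property of the count is needed.

\begin{rmk}
The proof uses that $X$ has dimension four, and we make no claim for $n>2$. We do not expect the error term $6d^3$ to be optimal. In particular, our results do not decide whether for fixed $R>1$ and $R_0$ the number of copies of $\widehat{B(R)}$ that can be packed into $\widehat{B(R_0)}$ is bounded.
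\end{rmk}

The article is organized as follows. Section \ref{section: curves} collects the facts that we need on holomorphic curves and ball packings in dimension four. In Section \ref{section: manifold} we construct the manifold $W$, and in Section \ref{section: congruence} we prove a congruence for counts of stable maps in the presence of a $\Z_q$-action. These are combined in Section \ref{section: invariant} to prove Proposition \ref{prop: equivariant}. In Section \ref{section: limit} we pass to the classical limit and prove Theorems \ref{thm: volume} and \ref{thm: limit}.

\section{Holomorphic curves and ball packings in dimension four}\label{section: curves}

Let $X$ be a symplectic blow-up of $\CP^2$ along $k$ disjoint balls. Denote by $H$ the class of a line and by $E_1,\dots,E_k$ the classes of the exceptional divisors. We identify $H_2(X;\Z)$ with $H^2(X;\Z)$, and write $(d;m_1,\dots,m_k)$ for the class $A=dH-\sum_i m_iE_i$. The first Chern class is $c_1(X)=(3;1,\dots,1)$. Put
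\[
\delta(A)=\frac{A^2+c_1(X)\cdot A}{2}=\frac{d(d+3)-\sum_i m_i(m_i+1)}{2}\,,\qquad
g(A)=1+\frac{A^2-c_1(X)\cdot A}{2}\,.
\]
Then
\begin{equation}\label{eq: delta plus g}
\delta(A)+g(A)=A^2+1\,.
\end{equation}
A class is \emph{exceptional} if it is represented by a symplectically embedded sphere of square $-1$. The set of exceptional classes does not depend on the sizes of the blow-ups. Those other than $E_1,\dots,E_k$ have $d\ge1$ and $m_i\ge0$, and all of them have $\delta=0$.

We say that $A=(d;m_1,\dots,m_k)$ is \emph{admissible} if $d\ge1$ and one of the following holds:
\begin{itemize}
\item[(a)] $A$ is exceptional;
\item[(b)] $A^2>0$, $\delta(A)\ge0$, and $A\cdot E\ge0$ for every exceptional class $E$.
\end{itemize}
In both cases $m_i\ge0$, and $\delta(A)\ge0$ implies $m_i\le d$.

By a \emph{$J$-holomorphic cycle} we mean a finite sum, with positive integer coefficients, of distinct closed irreducible $J$-holomorphic curves. An embedded curve $C$ through given points is \emph{regular} if its normal Cauchy--Riemann operator, restricted to the sections vanishing at these points, is an isomorphism. Its sign $\epsilon(C)$ is then the mod $2$ spectral flow from this operator to an invertible complex linear one. The following result combines the structure theorem for the curves counted by the Gromov invariant \cite{Taubes-counting,McDuff-lectures}, the equality of the Gromov and Seiberg--Witten invariants \cite{Taubes-book,LL-equivalence}, and the wall crossing formula \cite{LL-wall}. See also \cite{McDuff-deformation}.

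\begin{prop}\label{prop: Taubes}
Let $A$ be admissible. For a generic compatible almost complex structure $J_X$ on $X$ and generic points $x_1,\dots,x_{\delta(A)}$, there are finitely many $J_X$-holomorphic cycles of class $A$ through these points. Each of them is a connected embedded regular curve of genus $g(A)$ with multiplicity one, and $\sum_C\epsilon(C)=\pm1$.
\end{prop}

The class $H$ is admissible and has positive square. By positivity of intersections, it follows that for generic $J_X$
\begin{equation}\label{eq: H nef}
H\cdot S\ge0\quad\text{for every $J_X$-holomorphic curve $S$ in $X$.}
\end{equation}

We also use the solution of the ball packing problem \cite{MP,McDuff-deformation,Biran,LL-canonical}, in the form given for instance in \cite{Hutchings}.

\begin{prop}\label{prop: packing criterion}
Let $R_0,\dots,R_k$ be positive. The disjoint union of the open balls $B(R_1),\dots,B(R_k)$ embeds symplectically into $B(R_0)$ if and only if the class $L=(R_0;R_1,\dots,R_k)$ satisfies $L^2\ge0$ and $L\cdot E\ge0$ for every exceptional class $E$.
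\end{prop}

\begin{lemma}\label{lemma: admissible suffice}
Let $R_0,\dots,R_k$ be positive, and suppose that $\sum_i m_iR_i\le dR_0$ for every admissible class. Then the disjoint union of $B(R_1),\dots,B(R_k)$ embeds symplectically into $B(R_0)$. In particular $\sum_{i\ge1}R_i^2\le R_0^2$.
\end{lemma}

\begin{proof}
By hypothesis $L\cdot E\ge0$ for every exceptional class $E$, so we only have to show that $L^2\ge0$. If not, $s=(\sum_{i\ge1}R_i^2)^{1/2}$ is greater than $R_0$, and
\[
L\cdot(s;R_1,\dots,R_k)=s\,(R_0-s)<0\,.
\]
Choose a rational class $A_0=(s';R_1',\dots,R_k')$ with $s'>s$ and $0<R_i'\le R_i$, so close to $(s;R_1,\dots,R_k)$ that $L\cdot A_0<0$. Then $A_0^2>0$ and $A_0\cdot E_i>0$, and for any other exceptional class we have $A_0\cdot E\ge L\cdot E\ge0$. A sufficiently large integral multiple $A$ of $A_0$ has $\delta(A)\ge0$. It is thus admissible, and $L\cdot A<0$ contradicts the hypothesis.
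\end{proof}

\section{The convex symplectic manifold associated to a contact packing}\label{section: manifold}

In this section $B_1,\dots,B_k$ are disjoint symplectically embedded closed balls in $\R^4$ of integer capacities $R_1,\dots,R_k$, and $R_0$ is a positive integer. We let $\Z_q\subset S^1$ act on $\R^4\times S^1$ by translations, and we assume that a compactly supported $\Z_q$-equivariant contactomorphism $\phi$ sends every $\widehat{B_i}$ into $\widehat{B(R_0)}$. As before, $L=(R_0;R_1,\dots,R_k)$.

\begin{prop}\label{prop: W}
There are a symplectic $6$-manifold $(W,\omega)$ with a symplectic $\Z_q$-action, a closed symplectic submanifold $X\subset W$ and a positive integer $c$ with the following properties.
\begin{itemize}
\item[(i)] $X$ is a symplectic blow-up of $\CP^2$ along $k$ balls, with $[\omega|_X]=L+cH$. Its normal bundle $N$ has $c_1(N)=-L$.
\item[(ii)] The action is trivial on $X$ and free on $W\smallsetminus X$. On $N$ it is the multiplication by the $q$-th roots of unity.
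\item[(iii)] There is a $\Z_q$-invariant retraction $\pr:W\to X$ that is a homotopy equivalence.
\item[(iv)] There are a proper function $f:W\to[1,\infty)$, a number $t>1$ and an invariant $\omega$-tame almost complex structure $J_\infty$ on $\{f\ge t\}$ for which $f$ is strictly plurisubharmonic.
\end{itemize}
\end{prop}

\begin{proof}
We first blow up the balls, and then apply two symplectic cuts \cite{Lerman-symplectic} to the symplectization of the resulting contact manifold.

\emph{Step 1: blowing up.}
Remove from $\R^4$ the interiors of the $B_i$ and collapse the Hopf circles in their boundaries. Since the $R_i$ are integers, the symplectic form of this blow-up is the curvature of a connection form $\alpha$ on a principal circle bundle $Y$. The complement of the balls is simply connected, so over it $(Y,\alpha)$ can be identified $S^1$-equivariantly with $\big((\R^4\smallsetminus\bigcup_iB_i)\times S^1,\alpha_0\big)$.

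Choose $0<\varepsilon<R_0/3$ such that $\phi(\widehat{B_i})\subset\widehat{B(R_0-3\varepsilon)}$ for all $i$. Choose $M>R_0$ such that $\widehat{B(M)}$ contains the $\widehat{B_i}$ and the support of $\phi$. The preimage by $\phi$ of $\{\pi|z|^2>R_0-3\varepsilon\}\times S^1$ is disjoint from the $\widehat{B_i}$. It is thus an open subset of $Y$, and its complement is compact. Pulling back polar coordinates by $\phi$, we obtain on this subset coordinates
\[
(\rho,w,\vartheta)\in(R_0-3\varepsilon,\infty)\times S^3\times S^1\,,\qquad\phi^*\alpha_0=d\vartheta+\rho\,\eta\,.
\]
Here $\rho$ is the pullback of $\pi|z|^2$, and $\eta$ is the standard connection form of the Hopf fibration, with fibres of length $1$. For $\rho\ge M$ these are the usual polar coordinates. Since $\phi$ is equivariant, $\Z_q$ acts by translating $\vartheta$. Choose a $\Z_q$-invariant function $\sigma$ on $Y$ such that $e^{-\sigma}\alpha=\phi^*\alpha_0$ on $\{\rho\ge R_0-2\varepsilon\}$. It vanishes for $\rho\ge M$, and so it is bounded.

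\emph{Step 2: two circle actions.}
Consider the symplectization $SY=(0,\infty)\times Y$, with Liouville form $\Lambda=p\,\alpha$, and put $P=e^\sigma p$. The function $p$ generates the circle action of the principal bundle $Y$. Over $\{\rho>R_0-2\varepsilon\}$ we have $\Lambda=P\,(d\vartheta+\rho\,\eta)$, and the function
\[
h=P\,(\rho-R_0)
\]
generates the flow $(w,\vartheta)\mapsto(e^{2\pi is}w,\vartheta-R_0s)$. As $R_0$ is an integer, this is a free circle action. Both circle actions commute with $\Z_q$. Over $\{\rho\geq M\}$ they commute with each other and generate a free torus action. Elsewhere they need not commute.

Let $\tau:\R\to[0,1]$ be a smooth function, equal to $0$ on $(-\infty,\log2]$ and to $1$ on some interval $[T,\infty)$, with $|\tau'|\cdot\max|\sigma|<1$. The $\Z_q$-invariant function
\[
f=p\,e^{\tau(\log p)\,\sigma}
\]
satisfies $\partial f/\partial p>0$. It equals $p$ for $p\le2$ and $P$ for $p\ge e^T$. Fix an integer
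\[
c>(M-R_0)\,e^{T+1+\max|\sigma|}\,.
\]
At a point with $h\ge c$ and $p\le e^{T+1}$ we then have $\rho=R_0+h/P>M$. This has two consequences. The two circle actions commute near $\{h\ge c\}\cap\{p\le2\}$, and $f=P$ in a neighborhood of $\{h\ge c\}$.

\emph{Step 3: the cuts.}
Remove from $SY$ the open sets $\{p<1\}$ and $\{h>c\}$. On the hypersurfaces $\{p=1\}$ and $\{h=c\}$, collapse the orbits of the circle actions generated by $p$ and $h$ respectively. By Step 2, near the intersection of the two hypersurfaces this is the symplectic cut for a free torus action. The result is therefore a smooth symplectic manifold $(W,\omega)$, on which $\Z_q$ acts. Let $X$ be the image of $\{p=1\}$.

The circle action generated by $p$ descends to $\{p<2\}\subset W$. It fixes $X$ and rotates the normal bundle $N$ with weight one. Its reduced space at level $p$ is the blow-up of the closed ball of capacity $R_0+c/p$ along the $B_i$, with the boundary collapsed to a line and the symplectic form multiplied by $p$. This is a blow-up of $\CP^2$ with symplectic class $pL+cH$. For $p=1$ we obtain $X$, and the Duistermaat--Heckman formula gives $c_1(N)=-L$. This proves (i). The circle action generated by $h$ is free already on the factor $S^3$, on which $\Z_q$ acts trivially. Hence $\Z_q$ acts freely on the image of $\{h=c,\ p>1\}$, and (ii) follows.

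Near each of the two hypersurfaces, $f$ is invariant by the corresponding circle action. So $f$ descends to a smooth invariant proper function $W\to[1,\infty)$, which has a Morse--Bott minimum along $X$. It has no other critical points. Indeed, $\partial f/\partial p>0$ away from the cuts, and on $\{h=c\}=\{\rho=R_0+c/P\}$ the function $f=P$ is a submersion. The negative gradient flow of $f$ for an invariant metric now gives (iii).

\emph{Step 4: the end.}
Let $\chi:\R\to[0,1]$ be smooth and non-decreasing, equal to $0$ near $(-\infty,R_0-2\varepsilon]$ and to $1$ on $[R_0-\varepsilon,\infty)$. Let $F$ be the diffeomorphism of $SY$ that is given over $\{\rho>R_0-2\varepsilon\}$ by
\[
(P,\rho,w,\vartheta)\mapsto\Big(P,\ \rho+\frac{c\,\chi(\rho)}{P},\ w,\ \vartheta\Big)
\]
and is the identity elsewhere. It commutes with $\Z_q$ and with the circle action of $h$. It satisfies $h\circ F=h+c$ near $\{h=0\}$, and
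\[
F^*\Lambda=\Lambda+c\,\chi(\rho)\,\eta\,.
\]
For large $t$ it thus identifies $\{f\ge t\}\subset W$ with the part $\{P\ge t\}$ of the cut of $SY$ at $h=0$. Since $h$ is homogeneous, the latter cut is the symplectization, with radial coordinate $P$, of a closed contact manifold $(Y',\alpha')$, the contact cut \cite{Lerman-contact} of $Y$ along $\{\rho=R_0\}$. Near this hypersurface the form $\beta=d(\chi(\rho)\eta)$ is pulled back from $\CP^1$, so $\beta$ descends to a smooth $2$-form on $Y'$. We conclude that
\[
\{f\ge t\}=[t,\infty)\times Y'\,,\qquad f=P\,,\qquad\omega=d(P\alpha')+c\,\beta\,.
\]
Let $J_\infty$ be an almost complex structure that is invariant by $\Z_q$ and by dilations, sends $P\,\partial_P$ to the Reeb vector field of $\alpha'$, and restricts to a $d\alpha'$-compatible structure on $\ker\alpha'$. Then $-d(dP\circ J_\infty)=d(P\alpha')$ and $d(P\alpha')(v,J_\infty v)=P\,|v|^2$ for a dilation invariant metric, with respect to which $\beta$ is bounded. So $P$ is strictly plurisubharmonic, and $\omega$ tames $J_\infty$ if $t$ is large enough. This proves (iv).
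\end{proof}

\section{A congruence for $\Z_q$-equivariant moduli spaces of stable maps}\label{section: congruence}

In this section $q$ is a prime, $(W,\omega)$ is any symplectic manifold with $[\omega]$ integral and with a symplectic $\Z_q$-action, and $J$ is an invariant $\omega$-tame almost complex structure. Let $A\in H_2(W;\Z)$ be an invariant class, and let
\[
\M=\overline{\M}_{g,n}(W,A;J)
\]
be the space of stable maps of genus $g$ and class $A$ with $n$ marked points. We assume that all of them have image in a fixed compact subset of $W$. Then $\M$ is compact, and $\Z_q$ acts on it by composition.

Let $Z\subset W^n$ be a closed cooriented submanifold whose codimension is the virtual dimension of $\M$, and put $\M_Z=\ev^{-1}(Z)$. We call $u\in\M_Z$ \emph{regular} if its domain is smooth, it has no non-trivial automorphisms, and the linearization at $u$ of the Cauchy--Riemann equation together with the constraint $\ev(u)\in Z$ is an isomorphism. Here the complex structure of the domain and the marked points are allowed to vary. A regular element is isolated in $\M_Z$. It has a sign $\epsilon(u)$, which is defined as usual by deforming the linearized Cauchy--Riemann operator to a complex linear one \cite{MSal}.

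We need a global Kuranishi chart for $\M$ that is compatible with the action.

\begin{prop}\label{prop: chart}
There are a compact Lie group $G$, a smooth $(G\times\Z_q)$-manifold $\T$, an equivariant vector bundle $\E\to\T$ with a continuous equivariant section $s$, and a continuous $G$-invariant and $\Z_q$-equivariant map $\ev:\T\to W^n$, with the following properties.
\begin{itemize}
\item[(i)] $G$ acts with finite stabilizers. There is a $\Z_q$-equivariant homeomorphism $s^{-1}(0)/G\cong\M$, under which stabilizers correspond to automorphism groups and $\ev$ corresponds to the evaluation map.
\item[(ii)] The bundles $T\T/\mathfrak g$ and $\E$ have invariant complex structures, and the difference of their ranks is the virtual dimension of $\M$.
\item[(iii)] Let $u\in\M_Z$ be regular. On $\T/G$, the local degree at $u$ of the pair formed by $s$ and the component of $\ev$ normal to $Z$ is $\epsilon(u)$, up to a sign that does not depend on $u$.
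\end{itemize}
\end{prop}

\begin{proof}
For closed $W$ and without the group action, such charts are constructed in \cite{AMS21} in genus zero, and in \cite{AMS23,HS} in all genera. Equivariant versions for Hamiltonian actions are given in \cite[Section 5]{Hirschi} and \cite[Section 6]{Yan}. We go through the construction of \cite{HS} to check that it applies to our situation.

One starts from a complex linear connection on $TW$ and a polarization, i.e.\ a Hermitian line bundle $\mathcal O_W(1)$ with a connection whose curvature tames $J$. To a map $u$ from a nodal curve $C$ one associates a holomorphic line bundle $\mathfrak L_u$ on $C$, which is a large power of a fixed tensor product of the dualizing sheaf and copies of $u^*\mathcal O_W(1)$. If $u$ is stable, a basis of sections of $\mathfrak L_u$ embeds $C$ into a projective space $\CP^a$. Let $\mathcal B$ be the complex manifold that parametrizes such marked curves in $\CP^a$, and let $G=PU(a+1)$. One chooses next a continuous $G_\C$-equivariant map $\Theta$, with values in $G_\C/G$, on the space of pairs $(C,u)$ with $C\in\mathcal B$ and $u$ close to $\M$. A point of $\T$ is then a tuple $(C,u,\nu,\kappa)$ of the following kind. The element $\nu$ belongs to a finite dimensional space of holomorphic sections of $u^*TW$ twisted by a high degree bundle from $\CP^a$, and $u$ solves the Cauchy--Riemann equation perturbed by $\nu$. The element $\kappa\in H^1(C,\mathcal O_C)$ is a logarithm of $\mathcal O_C(1)\otimes\mathfrak L_u^{-1}$. The section is $s=(\log\Theta,\nu,\kappa)$, and $\E$ is the sum of $\mathfrak g$ and two complex bundles. For a sufficiently high twisting degree the perturbed equation is regular along $s^{-1}(0)$, and one replaces $\T$ by a small neighborhood of this set.

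Closedness of $W$ is used only to obtain the polarization and the compactness of $\M$. We have both by assumption, and the rest of the construction takes place near the images of the elements of $\M$.

The choices can be made $\Z_q$-invariant. We average the connection on $TW$. For $\mathcal O_W(1)$ we take the tensor product of the $q$ translates of a line bundle with curvature $\omega$. We replace $\Theta(C,u)$ by the center of mass of the points $\Theta(C,\gamma\circ u)$, $\gamma\in\Z_q$, in the non-positively curved symmetric space $G_\C/G$. The twisting degree is chosen afterwards. Then
\[
\gamma\cdot(C,u,\nu,\kappa)=(C,\ \gamma\circ u,\ d\gamma(\nu),\ \kappa)
\]
defines an action of $\Z_q$ on $\T$ that commutes with $G$ and lifts to $\E$, and $s$ and $\ev$ are equivariant. This gives (i), with $\T$ a topological manifold.

By \cite{Swaminathan} and \cite[Section 2.2]{HS}, the projection $\T\to\mathcal B$ is a topological submersion with a fibrewise smooth structure that is characterized by a universal property. This structure is therefore preserved by $\Z_q$, which acts trivially on $\mathcal B$. The smoothing theory of \cite[Section 4]{AMS21} applies to such actions of arbitrary compact Lie groups, and we apply it to $G\times\Z_q$. After stabilizing the chart by a representation, we obtain an invariant smooth structure whose tangent bundle is, up to this stabilization, the sum of $T\mathcal B$ and the vertical tangent bundle $T^v\T$.

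The bundle $T^v\T$ is the kernel of a family of real linear Cauchy--Riemann type operators. Join these operators linearly to their complex linear parts, and add a finite rank complex bundle that makes the whole path surjective. Taking the sum of its translates, we may assume that this bundle is $(G\times\Z_q)$-equivariant. We obtain an invariant stable complex structure on $T^v\T$. Since $T\mathcal B$ and $\mathfrak g\oplus\mathfrak g$ are complex, we also obtain one on $T\T/\mathfrak g-\E$. A last stabilization, by a bundle that contains a copy of $\E$, makes both $T\T/\mathfrak g$ and $\E$ complex. This gives (ii).

Property (iii) does not involve the action. It is the agreement of the virtual count with the classical one at regular points \cite{HS,Hirschi}: the orientation of the chart is defined by the same deformation to complex linear operators as $\epsilon(u)$.
\end{proof}

Let $\K_c$ denote K-theory with compact supports, and $R(\Z_q)$ the representation ring. For an invariant open subset $\mathcal U$ of $\T$ there is a homomorphism
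\[
\ind:\K_{c,G\times\Z_q}(\mathcal U)\longrightarrow R(\Z_q)\,.
\]
It is obtained by multiplying with the Thom class of the complex bundle $T\mathcal U/\mathfrak g$, taking the index of the resulting transversally elliptic symbol, and passing to the $G$-invariant part. It has the following properties, see \cite[Lectures 1--3]{Atiyah} and \cite[Section 2.3]{AMS23}.
\begin{itemize}
\item[(I1)] It is $R(\Z_q)$-linear and compatible with extension by zero to larger open sets.
\item[(I2)] The integer $\dim\ind(\xi)$ is the non-equivariant index of the image of $\xi$ in $\K_{c,G}(\mathcal U)$.
\item[(I3)] If $G$ acts freely on $\mathcal U$ and $\mathcal U/G$ is a ball, the non-equivariant index is the Bott isomorphism $\K_c(\mathcal U/G)\cong\Z$.
\end{itemize}

\begin{prop}\label{prop: congruence}
Let $Z=Z_1\times\dots\times Z_n$, where the $Z_j$ are compact invariant submanifolds of $W$ with invariant complex structures on their normal bundles, and the codimension of $Z$ is the virtual dimension of $\M$. Assume that
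\begin{itemize}
\item[(a)] for some $j$, the Thom class of $Z_j$ has zero image in the ordinary non-equivariant K-theory $\K^0(W)$;
\item[(b)] every element of $\M_Z$ that is fixed by $\Z_q$ is regular.
\end{itemize}
Then there are finitely many fixed elements $u$ in $\M_Z$, and $\sum_u\epsilon(u)\equiv0\pmod q$.
\end{prop}

\begin{proof}
The fixed elements form a closed set of isolated points of $\M_Z$. So they are finite in number and their complement $\M'$ in $\M_Z$ is compact. Since $q$ is prime, $\Z_q$ acts freely on $\M'$.

Let $\tau_\E$ and $\tau_Z$ be the equivariant Thom classes of $\E$ and of $Z\subset W^n$, and put
\[
\xi=s^*\tau_\E\cdot\ev^*\tau_Z\in\K_{c,G\times\Z_q}(\T)\,.
\]
The factor $s^*\tau_\E$ has compact support, and by (a) the other factor vanishes once the $\Z_q$-action is forgotten. By (I2) we thus have $\dim\ind(\xi)=0$.

The class $\xi$ is represented by a product of Koszul complexes that is exact outside the preimage of $\M_Z$ in $s^{-1}(0)$. Hence $\xi=\sum_u\xi_u+\xi'$, where $\xi_u$ comes from an arbitrarily small invariant neighborhood of the $G$-orbit of the fixed element $u$, and $\xi'$ comes from an arbitrarily small invariant neighborhood $\mathcal U'$ of the preimage of $\M'$. By (I3) and Proposition \ref{prop: chart} (iii), $\dim\ind(\xi_u)=\epsilon(u)$ up to a common sign. It remains to show that $q$ divides $\dim\ind(\xi')$.

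Let $\zeta$ be a faithful character of $\Z_q$. Given $v\in\M'$, choose a continuous function $\varphi$ on $\T/G$ that equals $1$ at $v$ and vanishes at the other points of its $\Z_q$-orbit. Then $\sum_\gamma\zeta(\gamma)^{-1}\varphi\circ\gamma$ is a function of weight $\zeta$ that does not vanish at $v$. By compactness, finitely many such functions, say $b$ of them, have no common zero on a small enough $\mathcal U'$. They form a nowhere vanishing equivariant section of the trivial bundle with fibre $\zeta^{\oplus b}$. Its Koszul complex is exact, and so $(1-\zeta)^b\,\xi'=0$ in $\K_{c,G\times\Z_q}(\mathcal U')$. By (I1),
\[
(1-\zeta)^b\ind(\xi')=0\quad\text{in }R(\Z_q)\,.
\]
The character of $\ind(\xi')$ therefore vanishes at every non-trivial element of $\Z_q$. The multiplicity of the trivial representation in $\ind(\xi')$ is then $\frac1q\dim\ind(\xi')$, and this is an integer.
\end{proof}

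\section{$\Z_q$-invariant curves and the equivariant packing inequality}\label{section: invariant}

In this section we prove Proposition \ref{prop: equivariant}. Let $(W,\omega)$, $X$, $N$ and $c$ be given by Proposition \ref{prop: W}. We identify the homology and cohomology of $W$ with those of $X$. In particular $[\omega]=L+cH$ is integral, and $\Z_q$ acts trivially on homology. Let $A=(d;m_1,\dots,m_k)$ be as in Proposition \ref{prop: equivariant}, and write $\delta=\delta(A)$ and $g=g(A)$. Suppose by contradiction that
\[
r:=-L\cdot A-A^2\ge1\,.
\]

Fix $J_X$ and $x_1,\dots,x_\delta$ as in Proposition \ref{prop: Taubes}, with $J_X$ also satisfying \eqref{eq: H nef}. Let $\mathcal C$ be the finite set of $J_X$-holomorphic curves of class $A$ through these points. Choose closed oriented embedded surfaces $\Sigma_1,\dots,\Sigma_r$ in $X$ with
\[
[\Sigma_1]=R_jH-R_0E_j\,,\qquad[\Sigma_2]=\dots=[\Sigma_r]=H\,,
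\]
where $j$ is the index in the statement of Proposition \ref{prop: equivariant}. Then
\begin{equation}\label{eq: Sigma}
L\cdot\Sigma_1=0\,,\qquad\prod_{l=1}^rA\cdot\Sigma_l=(dR_j-m_jR_0)\,d^{\,r-1}\not\equiv0\pmod q\,.
\end{equation}
We take the surfaces in general position. For every $C\in\mathcal C$ they are then transverse to $C$, and the finite sets $C\cap\Sigma_l$ are pairwise disjoint and avoid the points $x_i$. By a \emph{marked curve} we mean a tuple $(C,y_1,\dots,y_r)$ with $C\in\mathcal C$ and $y_l\in C\cap\Sigma_l$.

\begin{lemma}\label{lemma: connection}
There is a unitary connection on $N$ such that, for every marked curve, the holomorphic line bundle
\[
N|_C\,(-x_1-\dots-x_\delta-y_1-\dots-y_r)
\]
has vanishing $H^0$ and $H^1$.
\end{lemma}

\begin{proof}
By \eqref{eq: delta plus g} this bundle has degree $-L\cdot A-\delta-r=A^2-\delta=g-1$. So $H^0$ and $H^1$ have the same dimension, and they vanish outside a proper closed analytic subset of the Picard variety of $C$. Adding to the connection an imaginary $1$-form $ia$ on $X$ translates the class of $N|_C$ by the class of $(ia|_C)^{0,1}$ in $H^{0,1}(C)$. Forms supported in a given small disk of $C$ already fill $H^{0,1}(C)$, because a holomorphic $1$-form that vanishes on a disk is zero. Choosing on each $C\in\mathcal C$ a disk that meets no other curve of $\mathcal C$, we can thus move the bundles $N|_C$ arbitrarily and independently. A generic connection satisfies the finitely many conditions.
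\end{proof}

This connection and $J_X$ define an almost complex structure on the total space of $N$. Its holomorphic curves are the pairs formed by a $J_X$-holomorphic map $u$ and a holomorphic section of $u^*N$. We transport it to a neighborhood of $X$ in $W$ by an equivariant tubular neighborhood. It is tamed by $\omega$ along $X$, hence near $X$. Let $J$ be an invariant $\omega$-tame almost complex structure on $W$ that agrees with this structure near $X$, and with $J_\infty$ where $f$ is large. By the maximum principle, all closed non-constant $J$-holomorphic curves lie in a fixed compact set. We are thus in the setting of Section \ref{section: congruence}.

The next lemma is the place where the hypothesis $d<q$ is used to control the curves outside $X$.

\begin{lemma}\label{lemma: invariant cycles}
Every $\Z_q$-invariant $J$-holomorphic cycle of class $A$ in $W$ is contained in $X$.
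\end{lemma}

\begin{proof}
Let $S$ be an irreducible $J$-holomorphic curve that is not contained in $X$. Since $X$ is a $J$-holomorphic submanifold of codimension two, $-L\cdot S=X\cdot S\ge0$. Thus
\[
0<\omega(S)=L\cdot S+c\,H\cdot S\le c\,H\cdot S\,,
\]
and so $H\cdot S\ge1$.

Write the given cycle as $D_0+D_1$, where $D_0$ lies in $X$ and $D_1$ has no component in $X$. The cycle $D_1$ is invariant, and we claim that $q$ divides $H\cdot D_1$. The components that are not preserved by $\Z_q$ come in orbits of $q$ homologous curves with equal multiplicities. If a component $S$ is preserved, then $\Z_q$ acts on its normalization $\widetilde S$, and the action is non-trivial because $S\not\subset X$. Since $\pr$ is invariant, the map $\widetilde S\to W\to X$ factors through the map $\widetilde S\to\widetilde S/\Z_q$, which has degree $q$. So the class of $S$ is divisible by $q$, and the claim follows.

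If $D_1\ne0$ we obtain $H\cdot D_1\ge q$. But $H\cdot D_0\ge0$ by \eqref{eq: H nef}, and so $H\cdot D_1\le H\cdot A=d<q$. Hence $D_1=0$.
\end{proof}

Let $n=\delta+r$ and $\M=\overline{\M}_{g,n}(W,A;J)$, and let
\[
Z=\{x_1\}\times\dots\times\{x_\delta\}\times\Sigma_1\times\dots\times\Sigma_r\subset W^n\,.
\]
The normal bundle of $\Sigma_l$ in $W$ is the sum of $N$ and of its oriented normal plane bundle in $X$. It thus has an invariant complex structure, and so does $T_{x_i}W$. We have
\[
c_1(W)\cdot A=c_1(X)\cdot A-L\cdot A=(2\delta-A^2)+(A^2+r)=2\delta+r\,.
\]
Since $\dim W=6$, the virtual dimension of $\M$ is $2\big(c_1(W)\cdot A+n\big)=6\delta+4r$. This is the codimension of $Z$.

\begin{lemma}\label{lemma: fixed points}
The elements of $\M_Z$ that are fixed by $\Z_q$ are exactly the marked curves. They are regular, and the sum of their signs is $\pm\prod_lA\cdot\Sigma_l$.
\end{lemma}

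\begin{proof}
A marked curve, with marked points $x_1,\dots,x_\delta,y_1,\dots,y_r$, clearly defines a fixed element. Conversely, let $u$ be fixed. Its image cycle is invariant, so it lies in $X$ by Lemma \ref{lemma: invariant cycles}. By Proposition \ref{prop: Taubes} this cycle is a curve $C\in\mathcal C$ with multiplicity one. Hence $u$ has a single non-constant component, whose normalization is mapped isomorphically to $C$. As $C$ already has genus $g$, the rest of the domain consists of trees of constant spheres, each attached at one point. By stability such a tree carries at least two marked points, so two of the constraints would meet at a point of $C$. We have excluded this, and thus $u$ is a marked curve.

Since $u$ is an embedding, it has no automorphisms and its deformations are described by the normal operator of $C$ in $W$. By the choice of $J$, this operator is the direct sum of the normal operator of $C$ in $X$ and the operator $\bar\partial$ of $N|_C$. The constraints lie in $X$, so the linearized problem with constraints is block triangular, with the following diagonal blocks.
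\begin{itemize}
\item The normal operator of $C$ in $X$, on sections that vanish at the $x_i$. It is an isomorphism of sign $\epsilon(C)$.
\item The maps $T_{y_l}C\to T_{y_l}X/T_{y_l}\Sigma_l$, which account for the motion of the marked points $y_l$. They are isomorphisms, with the signs of the intersection points $y_l$.
\item The operator $\bar\partial$ of $N|_C$, on sections that vanish at all the $x_i$ and $y_l$. It is complex linear, and an isomorphism by Lemma \ref{lemma: connection}.
\end{itemize}
So $u$ is regular. Summing over the marked curves we obtain
\[
\sum_u\epsilon(u)=\sum_{C\in\mathcal C}\epsilon(C)\prod_{l=1}^rC\cdot\Sigma_l=\pm\prod_{l=1}^rA\cdot\Sigma_l\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: equivariant}]
Lemma \ref{lemma: fixed points} gives hypothesis (b) of Proposition \ref{prop: congruence}. We check that $\Sigma_1$ satisfies hypothesis (a). The group $\K^0(W)\cong\K^0(X)$ has no torsion, so it is enough to show that the Chern character of the Thom class of $\Sigma_1$ vanishes. This character lies in $H^4(W;\mathbb Q)\oplus H^6(W;\mathbb Q)$, and $H^6(W;\mathbb Q)=0$. Its component in $H^4(W;\mathbb Q)\cong\mathbb Q$ is, up to sign, the Poincar\'e dual of $\Sigma_1$. By \eqref{eq: Sigma}, the value of this class on $X$ is $c_1(N)\cdot\Sigma_1=-L\cdot\Sigma_1=0$.

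Proposition \ref{prop: congruence} and Lemma \ref{lemma: fixed points} now imply that $q$ divides $\prod_lA\cdot\Sigma_l$, which contradicts \eqref{eq: Sigma}. Therefore $-L\cdot A\le A^2$, and this is the required inequality.
\end{proof}

\section{Passing to the classical limit}\label{section: limit}

Recall that a compactly supported Hamiltonian diffeomorphism $\psi$ of $\R^4$ lifts to a contactomorphism
\[
\widetilde\psi(z,\theta)=\big(\psi(z),\theta+S(z)\big)
\]
for a suitable compactly supported function $S$. The lift is the time-1 map of a compactly supported contact isotopy, and it sends $\widehat D$ to $\widehat{\psi(D)}$ for every $D\subset\R^4$.

Let $U$ and $V$ be bounded open subsets of $\R^4$. We say that $U$ \emph{squeezes into $V$ at large scale} if there is a coarse contact squeezing of $\widehat{\lambda U}$ into $\widehat{\lambda V}$ for an unbounded set of values of $\lambda$. We say that a compact subset of $\R^4\smallsetminus\overline V$ is \emph{removable} if it can be sent outside any given ball by a Hamiltonian diffeomorphism with compact support in $\R^4\smallsetminus\overline V$.

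\begin{prop}\label{prop: transfer}
Suppose that $U$ squeezes into $V$ at large scale, and that $V\subset B(R_0)$. Let $B_1,\dots,B_l$ be disjoint symplectically embedded closed balls in $U$. Let $B_{l+1},\dots,B_k$ be disjoint symplectically embedded closed balls in $B(R_0)\smallsetminus\overline V$ whose union is removable. Then the capacities $R_i$ of these balls satisfy $\sum_{i=1}^km_iR_i\le dR_0$ for every admissible class.
\end{prop}

\begin{proof}
Let $\phi$ be a coarse contact squeezing of $\widehat{\lambda U}$ into $\widehat{\lambda V}$. Choose $M$ such that $\widehat{B(M)}$ contains $\widehat{\lambda U}$ and the support of $\phi$. By removability and rescaling, there is a Hamiltonian diffeomorphism $\psi$, with compact support in the complement of $\lambda\overline V$, that sends $\lambda B_{l+1},\dots,\lambda B_k$ outside $B(M)$. The balls
\[
\lambda B_1,\ \dots,\ \lambda B_l,\ \psi(\lambda B_{l+1}),\ \dots,\ \psi(\lambda B_k)
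\]
are disjoint. The contactomorphism $\widetilde\psi^{-1}\circ\phi$ sends the prequantizations of the first $l$ of them into $\widehat{\lambda V}$, and those of the others onto $\widehat{\lambda B_{l+1}},\dots,\widehat{\lambda B_k}$. So it sends all of them into $\widehat{B(\lambda R_0)}$. For a fixed admissible class and large $\lambda$, Theorem \ref{thm: packing} gives
\[
\sum_im_iR_i\le dR_0+\frac{6d^3}{\lambda}\,.
\]
We conclude by letting $\lambda$ go to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: volume}]
Suppose that $U$ squeezes into $V$ at large scale. We have to show that $\vol(U)\le\vol(\overline V)$. Fix $R_0$ with $\overline V\subset B(R_0)$, and let $\varepsilon>0$.

Since $\R^4\smallsetminus\overline V$ is open and connected, it contains a compact connected set $Q$ that contains $\partial B(R_0)$ and all of $B(R_0)\smallsetminus\overline V$ except for a subset of volume less than $\varepsilon$. Take a grid of closed cubes so fine that the cubes meeting $Q$ are disjoint from $\overline V$. Let $\mathcal G$ be the graph whose vertices are the cubes that meet $Q$ or the complement of $B(R_0)$, two cubes being adjacent if they have a common facet. This graph is infinite and connected, and all its cubes are disjoint from $\overline V$. By the Vitali covering theorem there are disjoint closed round balls $B_{l+1},\dots,B_k$ in $B(R_0)$, each in the interior of a cube of $\mathcal G$, of total volume at least $\vol(B(R_0))-\vol(\overline V)-2\varepsilon$.

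Their union is removable. Indeed, if a cube of $\mathcal G$ contains no ball, then the contents of an adjacent cube can be translated into it by a Hamiltonian diffeomorphism supported in the interior of the union of the two cubes. Let $\mathcal F$ be a finite set of cubes of $\mathcal G$. Join an occupied cube in $\mathcal F$ to an empty cube outside $\mathcal F$ by a simple path in $\mathcal G$. Shift the contents of the occupied cubes along the path, starting from the last one, each to the position of the next one. The number of occupied cubes in $\mathcal F$ decreases by one, so after finitely many steps all of $\mathcal F$ is empty.

Choose also disjoint closed round balls $B_1,\dots,B_l$ in $U$ of total volume at least $\vol(U)-\varepsilon$. By Proposition \ref{prop: transfer} and Lemma \ref{lemma: admissible suffice}, the total volume of $B_1,\dots,B_k$ is at most $\vol(B(R_0))$. Thus $\vol(U)\le\vol(\overline V)+3\varepsilon$, and $\varepsilon$ was arbitrary.
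\end{proof}

For Theorem \ref{thm: limit} we recall the following results from \cite{CG}. A concave or convex toric domain is \emph{rational} if the region $\Omega$ is a polygon with rational slopes. A rational concave domain $U$ has finitely many positive \emph{weights} $a_1,\dots,a_l$. A rational convex domain $V$ has weights $(b;b_1,\dots,b_{l'})$, and $V\subset B(b)$. For every $s<1$ there are disjoint symplectically embedded closed balls of capacities $sa_i$ in $U$, and of capacities $sb_j$ in $B(b)\smallsetminus\overline V$. Cristofaro-Gardiner's theorem states that $U$ embeds symplectically into $V$ if and only if there is a symplectic embedding
\begin{equation}\label{eq: CG}
\bigsqcup_iB(a_i)\ \sqcup\ \bigsqcup_jB(b_j)\ \longrightarrow\ B(b)\,.
\end{equation}

\begin{lemma}\label{lemma: rational}
Let $U$ be a rational concave toric domain and $V$ a rational convex toric domain. If $U$ squeezes into $V$ at large scale then $U$ embeds symplectically into $V$.
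\end{lemma}

\begin{proof}
Any finite union of disjoint symplectically embedded closed balls in $\R^4\smallsetminus\overline V$ is removable. To see this, deform each embedding $\iota$ through the symplectic embeddings $\iota_t(z)=e^t\iota(e^{-t}z)$, $t\ge0$. The image of $\iota_t$ is contained in the dilation by $e^t$ of the image of $\iota$. Since $\overline V$ is star-shaped with respect to the origin, the deformed balls stay disjoint from each other and from $\overline V$, and they go to infinity. On any bounded time interval this isotopy extends to a Hamiltonian isotopy with compact support in $\R^4\smallsetminus\overline V$.

Proposition \ref{prop: transfer} thus applies to the balls of capacities $sa_i$ and $sb_j$, with $R_0=b$. Letting $s$ go to $1$, we see that $(b;a_1,\dots,a_l,b_1,\dots,b_{l'})$ satisfies the hypothesis of Lemma \ref{lemma: admissible suffice}. So the embedding \eqref{eq: CG} exists, and hence $U$ embeds into $V$.
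\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: limit}]
Suppose that $U$ embeds symplectically into $aV$, and let $t>1$. The compact set $t^{-1}\overline U$ is contained in the star-shaped domain $U$. By the extension after restriction principle (see \cite{Schlenk}), a compactly supported Hamiltonian diffeomorphism of $\R^4$ sends it into $aV$. Rescaling and lifting, we obtain for every $\lambda$ a contact squeezing of $\widehat{\lambda U}$ into $\widehat{\lambda taV}$. Hence $e_\lambda(U,V)\le e(U,V)$ for all $\lambda$, with either definition of $e_\lambda$.

Conversely, let $a>\liminf_{\lambda\to\infty}e_\lambda(U,V)$, where $e_\lambda$ is defined by coarse squeezings. Then $U$ squeezes into $aV$ at large scale. Given $t>1$, choose a rational concave domain $U'$ and a rational convex domain $V'$ with
\[
t^{-1}U\subset U'\subset U\,,\qquad aV\subset V'\subset taV\,.
\]
Then $U'$ squeezes into $V'$ at large scale, and by Lemma \ref{lemma: rational} it embeds symplectically into $V'$. So $e(U,V)\le t^2a$. It follows that $e(U,V)\le\liminf_{\lambda\to\infty}e_\lambda(U,V)$. Since every contact squeezing is a coarse one, this proves both statements.
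\end{proof}

\begin{thebibliography}{99}

\bibitem{AMS21} M. Abouzaid, M. McLean and I. Smith, \emph{Complex cobordism, Hamiltonian loops and global Kuranishi charts}, arXiv:2110.14320.

\bibitem{AMS23} M. Abouzaid, M. McLean and I. Smith, \emph{Gromov--Witten invariants in complex and Morava-local $K$-theories}, Geom. Funct. Anal. 34 (2024); arXiv:2307.01883.

\bibitem{Arlove} P.-A. Arlove, \emph{Contact non-squeezing in various closed prequantizations}, arXiv:2409.10334.

\bibitem{Atiyah} M. F. Atiyah, \emph{Elliptic operators and compact groups}, Lecture Notes in Math. 401, Springer, 1974.

\bibitem{AS} M. F. Atiyah and G. B. Segal, \emph{The index of elliptic operators II}, Ann. of Math. 87 (1968).

\bibitem{Biran} P. Biran, \emph{Symplectic packing in dimension 4}, Geom. Funct. Anal. 7 (1997).

\bibitem{Chiu} S.-F. Chiu, \emph{Nonsqueezing property of contact balls}, Duke Math. J. 166 (2017).

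\bibitem{CF} P. E. Conner and E. E. Floyd, \emph{Differentiable periodic maps}, Springer, 1964.

\bibitem{CG} D. Cristofaro-Gardiner, \emph{Symplectic embeddings from concave toric domains into convex ones}, J. Differential Geom. 112 (2019); arXiv:1409.4378.

\bibitem{EKP} Y. Eliashberg, S. S. Kim and L. Polterovich, \emph{Geometry of contact transformations and domains: orderability versus squeezing}, Geom. Topol. 10 (2006), 1635--1747.

\bibitem{Fraser} M. Fraser, \emph{Contact non-squeezing at large scale in $\R^{2n}\times S^1$}, Internat. J. Math. 27 (2016); arXiv:1512.08838.

\bibitem{FSZ} M. Fraser, S. Sandon and B. Zhang, \emph{Contact non-squeezing at large scale via generating functions}, arXiv:2310.11993.

\bibitem{Gromov} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985).

\bibitem{Guth} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. 172 (2008).

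\bibitem{GH} J. Gutt and M. Hutchings, \emph{Symplectic capacities from positive $S^1$-equivariant symplectic homology}, Algebr. Geom. Topol. 18 (2018).

\bibitem{Hind} R. Hind, \emph{Some optimal embeddings of symplectic ellipsoids}, J. Topol. 8 (2015).

\bibitem{Hirschi} A. Hirschi, \emph{Properties of Gromov--Witten invariants defined via global Kuranishi charts}, arXiv:2312.03625.

\bibitem{HS} A. Hirschi and M. Swaminathan, \emph{Global Kuranishi charts and a product formula in symplectic Gromov--Witten theory}, Selecta Math. 30 (2024); arXiv:2212.11797.

\bibitem{Hutchings} M. Hutchings, \emph{Recent progress on symplectic embedding problems in four dimensions}, Proc. Natl. Acad. Sci. USA 108 (2011).

\bibitem{Lerman-symplectic} E. Lerman, \emph{Symplectic cuts}, Math. Res. Lett. 2 (1995).

\bibitem{Lerman-contact} E. Lerman, \emph{Contact cuts}, Israel J. Math. 124 (2001).

\bibitem{LL-wall} T.-J. Li and A.-K. Liu, \emph{General wall crossing formula}, Math. Res. Lett. 2 (1995).

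\bibitem{LL-equivalence} T.-J. Li and A.-K. Liu, \emph{The equivalence between SW and Gr in the case where $b^+=1$}, Int. Math. Res. Not. (2001), no. 7.

\bibitem{LL-canonical} T.-J. Li and A.-K. Liu, \emph{Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$}, J. Differential Geom. 58 (2001).

\bibitem{McDuff-convex} D. McDuff, \emph{Symplectic manifolds with contact type boundaries}, Invent. Math. 103 (1991).

\bibitem{McDuff-lectures} D. McDuff, \emph{Lectures on Gromov invariants for symplectic 4-manifolds}, in: Gauge theory and symplectic geometry, Kluwer, 1997; arXiv:dg-ga/9606005.

\bibitem{McDuff-deformation} D. McDuff, \emph{From symplectic deformation to isotopy}, in: Topics in symplectic 4-manifolds, International Press, 1998.

\bibitem{MP} D. McDuff and L. Polterovich, \emph{Symplectic packings and algebraic geometry}, Invent. Math. 115 (1994).

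\bibitem{MSal} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{MSch} D. McDuff and F. Schlenk, \emph{The embedding capacity of 4-dimensional symplectic ellipsoids}, Ann. of Math. 175 (2012).

\bibitem{San11} S. Sandon, \emph{Contact homology, capacity and non-squeezing in $\R^{2n}\times S^1$ via generating functions}, Ann. Inst. Fourier 61 (2011).

\bibitem{Schlenk} F. Schlenk, \emph{Symplectic embedding problems, old and new}, Bull. Amer. Math. Soc. 55 (2018), 139--182.

\bibitem{Swaminathan} M. Swaminathan, \emph{Rel-$C^\infty$ structures on Gromov--Witten moduli spaces}, J. Symplectic Geom. 19 (2021).

\bibitem{Taubes-counting} C. H. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension 4}, J. Differential Geom. 44 (1996).

\bibitem{Taubes-book} C. H. Taubes, \emph{Seiberg Witten and Gromov invariants for symplectic 4-manifolds}, International Press, 2000.

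\bibitem{Uljarevic} I. Uljarevi\'c, \emph{A survey on orderability and contact non-squeezing}, arXiv:2504.12061.

\bibitem{Yan} G. Yan, \emph{Equivariant localization for $K(n)$-local Gromov--Witten invariants with applications to Gopakumar--Vafa invariants}, arXiv:2611.30975.

\bibitem{Zhang} B. Zhang, \emph{Capacities from the Chiu--Tamarkin complex}, arXiv:2103.05143.

\end{thebibliography}

\end{document}
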